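\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\GL}{\operatorname{GL}}

\title{Orbit closures of rank at least three are arithmetic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every $\GL_2(\R)^+$-orbit closure of translation surfaces of rank at least three is cut out by linear equations with rational coefficients. There is no hypothesis on the genus, the stratum, or the relative periods. This establishes Mirzakhani's arithmeticity conjecture in all ranks except rank two, where Eskin, McMullen, Mukamel, and Wright found counterexamples. The proof uses the local monodromy at the boundary to constrain the cone angles of degenerate surfaces.
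\end{abstract}

\tableofcontents

\section{Introduction}

An orbit closure $\M=\overline{\GL_2(\R)^+\cdot(X,\omega)}$ in a stratum $\Omega\M_g(\kappa)$ is linear in period coordinates, by Eskin, Mirzakhani, and Mohammadi \cite{EM,EMM}, and algebraic, by Filip \cite{Fil}. Its two basic invariants are its \emph{rank} $r$ and its \emph{degree} $d=[K:\Q]$, where $K$ is the smallest field over which its linear equations can be written. One calls $\M$ \emph{arithmetic} if $d=1$.

Eskin, Filip, and Wright \cite{EFW} showed that a stratum contains only finitely many orbit closures of rank at least two. Baldi and Urbanik \cite{BU} recovered this from the theory of atypical intersections. They also gave an algorithm listing the maximal atypical orbit closures, in answer to the first part of a question of Filip \cite[Qtn.~5.1.5]{FilN}; the second part asks for control of their invariants. These results treat one stratum at a time, and do not say which pairs $(r,d)$ occur as the genus grows. Here we determine the degree, in all genera at once, whenever $r\geq 3$.

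\subsection{The degree of an orbit closure, after Mirzakhani and Wright}

The following is recorded in the introduction of \cite{W15}.

\begin{conj}[Mirzakhani]\label{conj}
Orbit closures of rank greater than one are arithmetic.
\end{conj}

In rank two this is false: there is an example with $K=\Q(\sqrt5)$ in $\Omega\M_4(6)$ \cite{EMMW}. Our main result is that the conjecture holds in every other rank.

\begin{thm}\label{main}
Every orbit closure of rank at least three is arithmetic.
\end{thm}

\subsection{Applications}

The points with periods in $\Q(i)$ are dense in a rational linear subspace, so we obtain the following.

\begin{cor}
Square-tiled surfaces, and therefore Teichm\"uller curves, are dense in every orbit closure of rank at least three.
\end{cor}

In Hodge-theoretic terms, the absolute part of the tangent bundle of such an orbit closure is the cohomology of an $r$-dimensional isogeny factor of the Jacobian. The real multiplication in Filip's description \cite{Fil} thus plays a role only in ranks one and two. Here is a concrete consequence.

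\begin{cor}
Let $(X,\omega)$ be a surface of genus $g$ with an affine pseudo-Anosov map whose trace field has degree $g$. Then its orbit closure has rank at most two, or is a component of a stratum, or is a hyperelliptic locus.
\end{cor}

\begin{proof}
The Galois conjugates of the plane spanned by $\operatorname{Re}\omega$ and $\operatorname{Im}\omega$ span $H^1(X)$. An arithmetic orbit closure containing $(X,\omega)$ therefore has rank $g$, and these are classified in \cite{MW18}.
\end{proof}

\subsection{The strategy}

The difficulty is that degenerations disconnect surfaces. A non-arithmetic orbit closure may degenerate to several arithmetic pieces whose sizes are incommensurable. We proceed as follows.
\begin{enumerate}
\item[I.] Reduce to $\M$ of rank three and dimension six, and to the statement that the connected pieces of certain codimension one degenerations of $\M$ are arithmetic.
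\item[II.] Shrink horizontal saddle connections until the rank is one. The local monodromy relates the cone angles of the limit to its relative periods.
\item[III.] If the limit has two relative parameters, its zeros define a finite subset of a Euclidean plane. Use this set to show that the limit is arithmetic.
\item[IV.] Rotate the small part of the surface against the large part, and so carry the conclusion of III back to codimension one.
\end{enumerate}
Step III is a kind of crystallographic restriction. It has no counterpart with one relative parameter, which is all that rank two provides.

\subsection{Related works}

Conjecture \ref{conj} was known as a consequence of classification results, for instance in hyperelliptic components \cite{Api18} and in rank at least $g/2+1$ \cite{AW}. Apisa and Aulicino \cite{AA} classified the algebraically primitive orbit closures of degree two. Apisa and Wright \cite{AW} ask whether every orbit closure of rank at least three is a locus of covers of a stratum, and the preprint \cite{Con} reduces this to a property called contractivity. A positive answer would imply Theorem \ref{main}. We do not answer that question.

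Several of our tools have antecedents. Apisa \cite{Api} isolated the rigidity of cylinders in the boundary of an orbit closure without relative deformations. Our flips are a form of the overcollapse of cylinders used by Apisa and Wright, and the degenerations of \S\ref{sec:final} are cylinder degenerations in the sense of \cite{AW}. Lemma \ref{mono} is an instance of the monodromy argument of Benirschke and Benirschke--Dozier--Grushevsky \cite{Ben,BDG}. The iteration in \S\ref{sec:tri} is the numbers game of Mozes \cite{Moz} on a triangle.

\subsection{Outline of paper}

Section \ref{sec:recap} states the results we quote. Section \ref{sec:per} carries out Step II and introduces two moves on cylinder diagrams. Steps III and IV occupy \S\ref{sec:planar} and \S\ref{sec:codim}, and Step I is done in \S\ref{sec:final}.

\section{Recap on orbit closures}\label{sec:recap}

Our surfaces carry a non-empty finite set $\Sigma$ containing the zeros of $\omega$. We call every $P\in\Sigma$ a \emph{zero}, and write $2\pi\kappa_P$ for its cone angle. We prove Theorem \ref{main} in this generality. The results below extend to marked points by passing to a branched cover.

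We write $T\subset H^1(X,\Sigma;\mathbb C)$ for the tangent space of $\M$, and $p$ for the projection to $H^1(X)$. The rank is $\frac12\dim p(T)$, and elements of $T\cap\ker p$ are \emph{rel classes}. Where $\M$ crosses itself we fix a branch and follow it along paths. Non-zero real numbers are \emph{commensurable} if their ratio is rational.

\begin{thm}[\cite{W14,Fil,AEM}]\label{field}
The field $K$ is a totally real number field. The space $p(T)$ is symplectic, and its $d$ Galois conjugates are in direct sum.
\end{thm}

So $\M$ is arithmetic as soon as $T$ contains a rational class with non-zero absolute part. Conversely, if $\M$ is arithmetic, two integral cycles whose periods are non-zero and proportional on $T$ have commensurable periods.

\subsection{Cylinders}

Cylinders or saddle connections are \emph{$\M$-parallel} if their periods are proportional on $T$. A \emph{class} is a maximal collection of $\M$-parallel cylinders. It is \emph{generic} if all saddle connections on its boundary are $\M$-parallel to it. A cylinder $j$ has core curve $\gamma_j$, dual cocycle $\gamma_j^*$, circumference $c_j$, and height $h_j$. The \emph{twist space} of a horizontally periodic surface is the intersection of $T$ with the span of the horizontal $\gamma_j^*$.

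\begin{thm}[\cite{W15,MW17}]\label{cyl}
Let $A$ be a class.
\begin{enumerate}
\item The cocycle $\tau_A=\sum_{j\in A}h_j\gamma_j^*$ lies in $T$.
\item If the circumferences in $A$ are commensurable, $\M$ is arithmetic.
\item If $\M$ has no rel, the moduli in $A$ are commensurable.
\item Some horizontally periodic surface in $\M$ has the property that every element of $T$ vanishing on the horizontal core curves lies in the twist space.
\end{enumerate}
\end{thm}

Suppose that $\M$ has no rel. A combination of horizontal $\gamma_j^*$ pairs with $T$ in the same way as some combination of the $\tau_A$. Since $T$ is symplectic, the $\tau_A$ span the twist space. In (4) there are then exactly $r$ horizontal classes, and one of them may be taken generic. Indeed, the construction in \cite[\S8]{W15} can start from any surface. It uses only horocycle limits \cite{SW} and deformations vanishing on the horizontal core curves, and both preserve a generic horizontal class.

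\subsection{The boundary}

We use the partial compactification in which one deletes the part of the surface that shrinks and marks the resulting punctures. Limits may be disconnected. An invariant variety of disconnected surfaces is \emph{prime} if it is not a product.

\begin{thm}[{\cite{MW17}, \cite[Thm.~1.2, 1.3]{CW}, \cite[\S3]{AW}}]\label{bdry}
Let surfaces of $\M$ converge to $Y$, with space of vanishing cycles $V$. Then $Y$ lies in an invariant variety $\N$ with tangent space $T_\N=T\cap\Ann(V)$, and deformations of $Y$ in $\N$ lift to nearby surfaces of $\M$. Suppose that $\N$ is prime.
\begin{enumerate}
\item The $i$-th components of the surfaces of $\N$ fill out a dense subset of an orbit closure $\N_i$. The space $p(T_\N)$ is symplectic and projects isomorphically to each $p(T_{\N_i})$.
\item If $\N$ has codimension one, each $\N_i$ has rank at least $r-1$. It has rank $r$ if some rel class of $\M$ is non-zero on $V$.
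\end{enumerate}
\end{thm}

We say that $Y$, or $\N$, \emph{has arithmetic components} if every $\N_i$ is arithmetic.

\section{Horizontally periodic surfaces in rank three}\label{sec:per}

Until the end of \S\ref{sec:codim}, $\M$ has rank three and no rel.

\subsection{Chambers and rays}

On a horizontally periodic surface, an \emph{edge} is a horizontal saddle connection. It has \emph{type} $A|B$ if the cylinders on its two sides lie in the classes $A$ and $B$. A \emph{level} is a connected component of the union of the edges. The top and the bottom of a cylinder are its \emph{ends}. The edges cut a neighbourhood of a zero $P$ into $2\kappa_P$ \emph{corners}.

Suppose that $X\in\M$ is horizontally periodic with three classes. Write $c_j=\lambda_jq_A$ for $j\in A$, where $q_A$ is a linear function on $T$ defined over $K$ and $\lambda_j\in K$. From now on the $h_j$ are fixed numbers, proportional to the heights within each class.

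The twist space is Lagrangian, so it is the common kernel of $q_A,q_B,q_C$. The lengths of the edges are therefore $K$-linear functions of $q=(q_A,q_B,q_C)$. The cone on which they are all positive is called a \emph{chamber}.

Let $F$ be a non-zero face of a chamber. Let $q$ tend to an interior point of $F$, and shrink the cylinders whose circumference tends to zero. We write $X_F$ for the limit, whose heights and twists may be chosen freely class by class. We put
\[
n_A=\sum_{j\in A}c_jh_j .
\]

A \emph{ray} is a one-dimensional face $R$. At $X_R$, the space $T\cap\Ann(V)$ is spanned by $\operatorname{Re}\omega$ and the $\tau_A$ of the surviving classes. The corresponding variety is prime, since the ratios of the edge lengths are constant on it.

\subsection{Monodromy and potentials}

\begin{lem}\label{mono}
Let $X_\ep\in\M$, for small $\ep>0$, be horizontally periodic surfaces with a fixed cylinder diagram, fixed heights, and periods affine in $\ep$. Let $Y$ be the surface formed at $\ep=0$ by the cylinders of non-zero circumference. Let $\gamma_P\subset X_\ep$ be the loop that encircles the zero $P$ of $Y$. For every $\xi\in T$, the class
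\[
\sum_P\frac{\xi(\gamma_P)}{\kappa_P}\,\gamma_P^*
\]
lies in $T$, up to adding multiples of the $\gamma_j^*$ of the cylinders whose circumference tends to zero.
\end{lem}

\begin{proof}
In the space of multi-scale differentials \cite{BCGGM}, $X_\ep$ converges to a point whose upper part is $Y$ and whose lower part is the shrinking part rescaled by $1/\ep$. The vertical nodes are the non-peripheral $\gamma_P$, with $\kappa_P$ prongs. The horizontal nodes are the shrinking core curves. The local monodromy consists of multitwists along these curves.

Since $\M$ is algebraic, its local irreducible branch containing $X_\ep$ contains a punctured disc centred at the limit. The monodromy of this disc twists $m/\kappa_P$ times along each $\gamma_P$, for some $m>0$. It preserves the tangent space of $\M$ along the disc, which differs from $T$ by a multitwist commuting with it. Hence it preserves $T$, and so does its logarithm.
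\end{proof}

Let $R$ be a ray and $Y=X_R$. A \emph{potential} is a real function $\rho$ on the zeros of $Y$ such that:
\begin{itemize}
\item $\rho$ is constant on each level;
\item there are numbers $t_A=t_A(\rho)$ such that $\rho$ increases by $h_jt_A$ from the bottom to the top of each $j\in A$;
\item $\sum\kappa_P\rho(P)=0$ on each component of $Y$.
\end{itemize}
We give the space $E$ of potentials the inner product $\langle\rho,\rho'\rangle=\sum\kappa_P\rho(P)\rho'(P)$.

\begin{lem}\label{pot}
Every component of $Y$ meets every surviving class. A tuple $(t_A)$ comes from a potential if and only if $\sum n_At_A=0$. For real $\xi\in T$, the function $\rho^\xi(P)=\xi(\gamma_P)/\kappa_P$ is a potential, and all potentials arise in this way. If a level $\Lambda$ has $|\Lambda|$ edges, then
\begin{equation}\label{balance}
|\Lambda|\,\rho^\xi(\Lambda)=\sum_{j\text{ below }\Lambda}\xi(\gamma_j)-\sum_{j\text{ above }\Lambda}\xi(\gamma_j).
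\end{equation}
\end{lem}

\begin{proof}
The absolute tangent space at $Y$ is symplectic, and is spanned by $\operatorname{Re}\omega$ and an isotropic subspace. It therefore has dimension two. So $\sum t_A\tau_A$ is a rel class on $Y$ exactly when its pairing $\sum n_At_A$ with $\operatorname{Re}\omega$ vanishes. By Theorem \ref{bdry}(1), each $\tau_A$ is non-zero on each component.

The element of $T$ given by Lemma \ref{mono} vanishes on all core curves, so it lies in the twist space. This gives the first two properties of a potential. The third holds because the $\gamma_P$ of a component bound.

Both sides of \eqref{balance} equal $\sum_{P\in\Lambda}\xi(\gamma_P)$. Write $\xi(\gamma_j)=v_Ac_j$ for $j\in A$. Summing \eqref{balance} against a potential $\rho$ gives
\begin{equation}\label{pairing}
\langle\rho^\xi,\rho\rangle=\sum_A n_Av_At_A(\rho).
\end{equation}
Since the $v_A$ are arbitrary, the $\rho^\xi$ span $E$.
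\end{proof}

The \emph{label} of a zero $P$ is the vector $\pi(P)\in E$ with $\langle\pi(P),\rho\rangle=\rho(P)$. Levels and ends inherit labels. Define $w_A\in E$ by $\langle w_A,\rho\rangle=n_At_A(\rho)$. The only linear relation among these vectors is $\sum w_A=0$. Across a cylinder $j\in A$ the label increases by
\[
\hat h_j\,w_A,\qquad\text{where }\hat h_j=h_j/n_A .
\]
By \eqref{pairing} we have $\rho^\xi=\sum v_Aw_A$, so \eqref{balance} becomes
\begin{equation}\label{balance2}
|\Lambda|\,\langle\pi(\Lambda),w_A\rangle=\sum_{j\in A\text{ below }\Lambda}c_j-\sum_{j\in A\text{ above }\Lambda}c_j .
\end{equation}

\subsection{Flips}

Suppose that $Y=X_R$ has at least two classes, and let $B$ be one of them. Some potential increases across every cylinder of $B$. Hence a vertical segment in the closure $\overline B$ crosses boundedly many cylinders.

Shear $B$ by a parameter $\theta$. We call $\theta$ \emph{critical} if $\overline B$ contains a vertical saddle connection; such values form a discrete set. For non-critical $\theta$, an end of a cylinder outside $B$ \emph{sees} a zero $Q$ if a vertical separatrix from $Q$ reaches it inside $\overline B$. The \emph{distance} to $Q$ is the sum of the $\hat h_i$ of the cylinders crossed.

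We often use the following observation. Given a zero on one end of a cylinder of $B$ and an edge on the other end, a separatrix from that zero crosses that edge for an open set of $\theta$.

To \emph{flip} $B$, we fix a non-critical $\theta$ and deform by $-i\tau_B$ until the heights of $B$ have passed slightly beyond zero. Real parts of periods do not change, so no saddle connection vanishes.

\begin{lem}\label{flip}
The flipped surface belongs to a ray of another chamber. It has the same zeros, cone angles, potentials, and labels. Each class $A\neq B$ persists, with the same $c_j$ and $h_j$, and the rest of the surface is a single class $B'$. Each end of $A$ moves to the farthest zeros that it sees, if there are any. Moreover
\[
w_A'=w_A+\beta_Aw_B,\qquad w_{B'}=-\alpha w_B,
\]
with $\alpha>0$ and $\beta_A\geq0$. For every $j\in A$, the distances moved by its two ends add up to $\beta_A\hat h_j$.
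\end{lem}

\begin{proof}
When the heights of $B$ vanish, the surface is horizontally periodic. Modulo the other $\tau_A$, the remaining deformation is by a rel class. The height function is therefore single-valued near each level, and the flipped surface is horizontally periodic. A zero enters a cylinder precisely when one of its ends sees it, to a depth proportional to the distance.

Now make the same deformation at a point $q$ of the chamber close to $R$. Since $\theta$ is not critical, the short edges are not crossed by any zero, and they persist. The edges of the flipped $Y$ are annihilated by the twist space, so they too are horizontal at $q$. Together these cut the surface into cylinders.

We obtain a horizontally periodic surface of $\M$ with the same twist space. It has three classes, and each old $\tau_A$ with $A\ne B$ lies in $T$. So $A$ is still a class, its new heights are proportional to the $h_j$, and the new cylinders form one class. The formulas follow by comparing labels.
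\end{proof}

\subsection{Walls and rotation}\label{sec:walls}

Let $\N$ be a prime boundary variety of codimension one. A \emph{wall} of $\N$ is a two-dimensional face $F$ of a chamber, on which all three classes survive, and whose associated boundary variety is $\N$.

Suppose a surface $Y\in\N$ is approached by surfaces of $\M$ whose vanishing saddle connections are horizontal. Deform $Y$ in $\N$ to a horizontally periodic surface with three-dimensional twist space. Then the latter lies on a wall. Indeed, lift the deformation to $\M$. The vanishing saddle connections stay horizontal, and together with the edges of the limit they cut the lifted surface into cylinders. In particular, a flip at a boundary ray of a wall carries that wall to another wall.

Let $R$ be a boundary ray of a wall $F$. The edges of $X_F$ are those of $X_R$ together with \emph{short} edges, which vanish on $R$. Along the ends of the cylinders of $X_R$, each corner is replaced by a \emph{chain} of short edges, possibly empty. A zero of $X_R$ is \emph{active} if one of its corners carries a non-empty chain.

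\begin{lem}\label{rot}
There are walls $F_k$, $k\in\mathbb Z$, with $F_0=F$, which all degenerate to $X_R$ and have the same cylinders and the same constants $\lambda_j,h_j$. The wall $F_{k+1}$ continues $F_k$ on the other side of $R$. From $F_k$ to $F_{k+1}$, every chain moves counterclockwise to the next corner, crossing one edge of $X_R$. As a relative cycle, an edge $e$ of $X_R$ in $F_k$ is the sum of $e$ in $F_{k+1}$ and the chains that crossed it.
\end{lem}

\begin{proof}
Take the part of $X_F$ that shrinks on $R$, including any shrinking cylinders, and attach a half-plane for each corner of $X_R$. This is a meromorphic differential with $2\kappa_P$ half-planes around the pole corresponding to $P$. Inside $T_\N$ we can make all its periods proportional to a small complex parameter $\ep$. Gluing it back into $X_R$, with periods affine in $\ep$, gives surfaces of $\N$.

These are horizontally periodic when $\arg\ep=k\pi$, and this defines $F_k$. Turning $\ep$ by $\pi$ shifts the matching between half-planes and corners by one step. In the process, the chain immediately clockwise of an edge swings onto that edge and becomes its initial segment.
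\end{proof}

We refer to $F_k$ as \emph{time} $k$. Let $S_k(e)\ge 0$ be the total length of the chains crossing $e$ between times $k$ and $k+1$, in units of $|\ep|$. There is at most one such chain at each endpoint of $e$, and $S_k(e)$ is periodic in $k$. The other boundary ray of $F_k$ is its \emph{far end}.

\section{Rays with three classes}\label{sec:planar}

In this section $Y=X_R$ has three classes, so $E$ is a plane. The set of labels is finite and does not change under flips.

\begin{thm}\label{planar}
The surface $Y$ has arithmetic components, and one of the following holds.
\begin{enumerate}
\item[(T)] The number $\hat h_j$ is constant on each component of $Y$.
\item[(S)] There is an orthogonal basis $e_1,e_2$ of $E$ such that the non-zero labels on each component are $\pm se_1,\pm se_2$, for some $s>0$ depending on the component. Each of $e_1$, $e_2$, $e_1+e_2$, $e_1-e_2$ is parallel to the vector $w$ of some class after finitely many flips.
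\end{enumerate}
Given the constants $\lambda_j$ and $h_j$, there are finitely many possibilities for the point $[q_A:q_B:q_C]$, and only one in case (T).
\end{thm}

The last sentence follows from the rest. Choose a cylinder from each class in one component. In case (T) the three numbers $h_j/n_A$ agree; taking the component where they are smallest determines $[q]$. In case (S), the relation $\sum w_A=0$ leaves finitely many possibilities for their ratios.

For arithmeticity, it is enough to show that the heights in one class are constant on each component, possibly after flips. The restriction of its $\tau$ to a component is then a multiple of a rational class, and Theorem \ref{field} applies.

\subsection{The case where every flip moves both other classes}\label{sec:tri}

Assume that on every surface obtained from $Y$ by flips, every flip has both coefficients $\beta$ positive. We prove (T).

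Let $m_A=\min_{j\in A}\hat h_j$, and put
\[
u_A=m_Aw_A,\qquad G=u_A+u_B+u_C .
\]
The $u_A$ are differences of labels, so they take finitely many values.

Flip $B$, and apply Lemma \ref{flip} to a lowest cylinder of $A$, both for this flip and for its inverse. We find that $\beta_Am_A$ is at least $m_B$ and at least $\alpha m_{B'}$. The same holds for $\beta_Cm_C$. Hence
\[
G'=G+\delta w_B,\qquad \delta=\beta_Am_A+\beta_Cm_C-m_B-\alpha m_{B'}\geq0 .
\]
If $\delta=0$, the four terms are equal, and
\begin{equation}\label{game}
u_A'=u_A+u_B,\qquad u_{B'}=-u_B,\qquad u_C'=u_C+u_B .
\end{equation}

Choose a surface maximizing $|G|$, and suppose that $G\neq0$. Some class, say $B$, has $\langle G,u_B\rangle>0$. Flip it. Maximality forces $\delta=0$, so $G'=G$. By \eqref{game}, the sum $\sum_A\langle G,u_A\rangle^2$ increases by $2\langle G,u_B\rangle|G|^2>0$. This can be repeated forever, which contradicts finiteness.

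So $G=0$ always. Thus $m_A=m_B=m_C$ and $\delta=0$, and every $\beta$ equals $1$. In particular, an end of a cylinder $j$ never sees a zero at distance greater than $\hat h_j$.

If cylinders $i,j$ of different classes share an edge, each sees across the other for some shear, so $\hat h_i=\hat h_j$. Suppose that two cylinders of the same class share an edge. For some shear, a separatrix crosses both and is seen by a cylinder $j$ of another class. The last cylinder crossed already has $\hat h=\hat h_j$, so the distance exceeds $\hat h_j$. This is impossible, and (T) follows.

\subsection{The remaining case}

Assume now that, after some flips, a flip of $B$ has $\beta_A=0$. Let $L_1=\R w_B$ and $L_2=L_1^\perp$.

\begin{lem}\label{cross}
All labels lie on $L_1\cup L_2$.
\end{lem}

\begin{proof}
Let $\ell\in L_2$ be a potential with $t_A>0$, so that $t_B=0$ and $t_C<0$. Let $\theta_0$ be a critical shear adjacent to the given one. Call the vertical saddle connections in $\overline B$ at $\theta_0$ \emph{cuts}. Let $Y'$ be the limit obtained by collapsing $B$ at $\theta_0$. Its components correspond to those of the complement in $Y$ of the cuts and the zeros. The function $\ell$ descends to the zeros of $Y'$.

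\emph{Step 1. A zero of $Y'$ at which $\ell$ is maximal or minimal on its component does not come from a cut.}

Suppose that it does, and let $U\subset Y$ be the corresponding region. Then $U$ borders a cut on which $\ell$ has this extreme value. Moving horizontally into $U$, inside a cylinder of $B$, we reach a cut again. So $U$ lies to the right of one such cut and to the left of one.

Move the shear slightly from $\theta_0$ towards the given value. In the case of a maximum, the downward separatrix from the top of one of these two cuts now runs through $U$. It leaves $\overline B$ through the top of a cylinder in $U$. As $\ell$ is maximal there and $t_C<0$, this cylinder lies in $A$. In the case of a minimum, an upward separatrix from the bottom of a cut reaches $A$ in the same way. Either way $\beta_A>0$, a contradiction.

\emph{Step 2. Comparison of the two monodromies.}

Take $q$ in the chamber at distance $\ep$ from $R$, shear $B$ by $\theta_0+\ep\theta_1$, and collapse $B$. For a large fixed $\theta_1$, no vertical segment in $\overline B$ joins two zeros or short edges. So these are horizontally periodic surfaces of $\M$, with limit $Y'$.

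Apply Lemma \ref{mono} to them, with $\xi\in T$ real. The resulting element of $T$ vanishes on the short edges, on the cuts, and on the core curves of $A$ and $C$. It is therefore a combination of $\tau_A$ and $\tau_C$. Since it is a rel class on $Y'$, there is a number $\varphi(\xi)$ such that
\begin{equation}\label{second}
\xi(\gamma_P)/\kappa_P=\varphi(\xi)\,\bigl(\ell(P)-k_U\bigr)
\end{equation}
for all zeros $P$ of $Y'$. Here $k_U$ is the $\kappa$-weighted mean of $\ell$ on the component of $P$.

The sum $\sum_P\ell(P)\xi(\gamma_P)$ is the same on $Y$ and on $Y'$, since both are given by the right side of \eqref{pairing}. Thus
\begin{equation}\label{compare}
\langle\rho^\xi,\ell\rangle=\varphi(\xi)\sum_{P\in Y'}\kappa_P\bigl(\ell(P)-k_U\bigr)^2 .
\end{equation}
A zero of $Y$ lying on no cut has the same $\gamma_P$ and $\kappa_P$ in $Y'$. For such a zero, the left side of \eqref{second} is $\rho^\xi(P)$.

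Choose first $\rho^\xi=\ell$. By Step 1, the equation $\ell(P)=\varphi(\xi)(\ell(P)-k_U)$ holds for two different values of $\ell$ on each component. Hence $\varphi(\xi)=1$ and every $k_U$ vanishes. Now \eqref{compare} says that $\sum\kappa_P\ell(P)^2$ is the same on $Y$ and on $Y'$. Collapsing a cut lowers the total cone angle at its value of $\ell$ by $2\pi$. So every cut has $\ell=0$, which means that its endpoints have labels on $L_1$.

Choose next $\rho^\xi=w_B$. Then \eqref{compare} gives $\varphi(\xi)=0$. By \eqref{second}, a zero lying on no cut has its label on $L_2$.
\end{proof}

We now prove (S). Call a class \emph{oblique} if its vector $w$ lies on neither axis. Each of its cylinders joins a non-zero label on $L_1$ to a non-zero label on $L_2$. By \eqref{balance2}, every level with non-zero label is bordered by such cylinders, and they all lie on one side of it.

On each component, projection along $w$ is therefore a bijection between the non-zero labels on the two axes. Comparing the largest labels shows that the slope of $w$ is determined up to sign.

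In the given flip, $w_A$, $w_C$, and $w_C'$ have three distinct directions, none along $L_1$. They must be $L_2$ and the two oblique directions. Choose $e_i\in L_i$ so that the oblique directions are $e_1\pm e_2$, and say that $\pm se_i$ has \emph{size} $|s|$. All four directions occur, and on each component the labels of a given non-zero size come in fours. The two ends of an oblique cylinder have the same size. It remains to show that each component has only one non-zero size.

Either before or after the given flip, we can name the classes so that $w_B\in L_1$, $w_A\in L_2$, and $C$ is oblique. The labels of $B$ then lie on $L_1$, and those of $A$ on $L_2$.

We claim that $B$ and $C$ lie on opposite sides of every level with non-zero label on $L_1$. The side opposite to $C$ is occupied by $B$, so some flip of $C$ has $\beta_B>0$. Suppose that a cylinder $j\in B$ lies on the same side as $C$. The vectors $w_B$ and $w_C$ have opposite components along $L_1$, so the other end of $j$ has larger size. In the flip, the first end sees nothing, so the other end must move to $L_2$. This produces an oblique cylinder with ends of different sizes, which proves the claim.

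Hence each cylinder of $B$ has an end labelled $0$, or has ends on opposite half-axes. The same holds for $A$.

Now flip $B$. An end of $C$ of size $s$ on $L_1$ cannot see a zero of larger size on the opposite half-axis. Indeed its other end does not move, so the cylinder would become oblique with ends of different sizes. Applying this upwards and downwards, we find that:
\begin{itemize}
\item if a cylinder of $B$ has two non-zero ends, they have the same size;
\item if two cylinders of $B$ share an edge, which is necessarily labelled $0$, their other ends have the same size.
\end{itemize}
Again the same holds for $A$.

Finally, an edge of type $A|B$ is labelled $0$. For some flip of $B$, its cylinder in $A$ sees across its cylinder in $B$ and becomes oblique. So the size of the former is at least that of the latter. By symmetry they are equal.

Thus every cylinder has a well-defined size, and it does not change across edges. This proves (S), and shows that the heights in $C$ are constant on each component. Theorem \ref{planar} is proved. \qed

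\section{Arithmeticity in codimension one}\label{sec:codim}

\begin{thm}\label{codim}
Let $\M$ have rank three and no rel. Let $\N$ be a prime boundary variety of codimension one that has a wall. Then $\N$ has arithmetic components.
\end{thm}

By Theorem \ref{bdry}(1), every component of $X_F$ meets all three classes, for every wall $F$. By Theorems \ref{field} and \ref{cyl}(3), it suffices to find a wall and a class whose $\lambda_j$ are commensurable on each component of $X_F$.

Since $\N$ has odd dimension, it has a non-zero real rel class. On a wall this class has the form $\sum t_A\tau_A$, with $\sum n_At_A=0$ throughout $F$. It is given by a function $\psi$ on the levels of $X_F$. At most one of the $t_A$ vanishes.

\subsection{Walls on which some $t_A$ vanishes}

\begin{lem}\label{apex}
Let $R$ be a boundary ray of a wall on which only the class $A$ survives. Then all far ends have three classes, and the $\lambda_j$ are commensurable on each component of $X_R$.
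\end{lem}

\begin{proof}
Here $q_B$ and $q_C$ are proportional, and we take $|\ep|=q_B$. The class $A$ is adjacent to another class at time $0$, so there are non-empty chains. At all times they lie on cylinders of $A$. Hence $q_A$ cannot vanish at a far end, and Theorem \ref{planar} applies to each of them. Let the far end of $F_k$ be $q_A=a_kq_B$, where $a_k\in K$.

An edge $e$ of $X_R$ has length $\ell_eq_A+u_k(e)q_B$ at time $k$. By Lemma \ref{rot},
\begin{equation}\label{slopeA}
u_k(e)+u_{k+1}(e)=-S_k(e).
\end{equation}

Fix an embedding $\sigma:K\to\R$. Put $f(x)=\sigma(x)/x$ and $f_j=f(\lambda_j)$. Call an edge of $X_R$ \emph{bad} if $f_j$ differs on its two sides. We must show that there are no bad edges.

Suppose that a chain of length $sq_B$ lies on the cylinder $j$ at time $k$. The far end has arithmetic components, so
\begin{equation}\label{fs}
f(s)=f(a_k)f_j .
\end{equation}
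Each component of the far end contains a chain, and $f_j$ is constant on its cylinders from $A$. So multiplication by $f(a_k)$ maps the finite set $\{f_j\}_{j\in A}$ onto a set independent of $k$. Therefore $f(a_{k+1})=\pm f(a_k)$.

Suppose that a bad edge exists. A bad edge $e$ vanishes at every far end, so \eqref{slopeA} gives
\begin{equation}\label{bad}
\ell_e(a_k+a_{k+1})=S_k(e)\qquad\text{for all }k.
\end{equation}
In particular, a chain crosses $e$ at every step. By \eqref{fs}, $f(a_{k+1})=-f(a_k)$ for all $k$. Every edge at an active zero is crossed at some step. It is therefore bad, with opposite values of $f_j$ on its two sides.

Next, both endpoints of a bad edge $e$ are active. Otherwise the chain crossing $e$ always comes from the same cylinder $j$, and $f(S_k(e))=f(a_k)f_j$. Applying $\sigma$ to \eqref{bad} gives
\[
f(\ell_e)(a_k-a_{k+1})=f_j\,(a_k+a_{k+1}).
\]
Then $a_k$ is strictly monotone, whereas $a_k+a_{k+1}$ is periodic by \eqref{bad}.

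It follows that some level consists entirely of bad edges. The cylinders bordering it have $f_j=\pm\phi$ for some $\phi\neq0$, and we may assume that $\phi$ occurs below it. Each edge has opposite values on its two sides, so
\[
\sum_{j\text{ below},\ f_j=\phi}\lambda_j=\sum_{j\text{ above},\ f_j=-\phi}\lambda_j>0 .
\]
The embedding $\sigma$ multiplies the left side by $\phi$ and the right side by $-\phi$. This is a contradiction.
\end{proof}

\begin{lem}\label{equal}
Theorem \ref{codim} holds if some $t_A$ vanishes on some wall. This happens whenever a wall has a boundary ray of type (S).
\end{lem}

\begin{proof}
If $t_A=0$, then $q_B/q_C$ is constant on the wall. Decrease $q_B/q_A$, and use Lemma \ref{rot} to continue past each ray with three classes. By the last assertion of Theorem \ref{planar}, we meet finitely many. We arrive at a wall $F$ bounded by a ray $R$ as in Lemma \ref{apex} and a ray $R'$ with three classes.

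Every edge of $X_F$ survives on $R$ or on $R'$. In either case, the circumferences at $R'$ of its two cylinders are commensurable. This proves the first assertion.

Now let a wall $F$ have a boundary ray $R$ of type (S). Each level of $X_R$ lies in a level of $X_F$. On $X_R$, the function $\psi$ differs from a non-zero potential $\bar\psi$ by a constant on each component. Choose a real $\xi\in T_\N$ with $q(\xi)$ not proportional to $R$. Then $\rho^\xi\neq0$, and $\rho^\xi\perp\bar\psi$ by \eqref{pairing}.

Suppose that $\bar\psi$ is orthogonal to none of $e_1$, $e_2$, $e_1\pm e_2$. On each component, $\bar\psi$ is then maximal at exactly one label, and these labels all lie on one half-axis. Let $\Lambda$ be a level of $X_F$ where $\psi$ is maximal. The levels of $X_R$ contained in $\Lambda$ have labels on that half-axis. Sum \eqref{balance} over them. The right side vanishes, because $\xi$ is a cohomology class on $X_F$. So the half-axis is orthogonal to $\rho^\xi$, and the other axis is orthogonal to $\bar\psi$. This is a contradiction.

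After suitable flips, we therefore obtain a wall with a class whose $w$ is orthogonal to $\bar\psi$. That class has $t=0$.
\end{proof}

\subsection{Walls on which no $t_A$ vanishes}

We may now assume that no $t_A$ vanishes on any wall, so all boundary rays of walls with three classes have type (T). Rescale the $q_A$ and $\lambda_j$ so that $q_A=n_A|t_A|$. On a wall, one of the $q$'s is then the sum of the other two. Put
\[
I_C=\{q_C=q_A+q_B,\ q_A,q_B\geq0\},
\]
and define $I_A$ and $I_B$ similarly. A wall is \emph{full} if it is all of one of these cones. Otherwise it has a boundary ray of type (T).

Suppose that $F\subset I_C$ has the boundary ray $R=\{q_A=0\}$, and take $|\ep|=q_A$. Then $F_k\subset I_C$ for even $k$ and $F_k\subset I_B$ for odd $k$. Accordingly, we call $C$ the \emph{larger} class at even times and $B$ the larger class at odd times. An edge $e$ of $X_R$ has length $\ell_e\min(q_B,q_C)+u_k(e)q_A$ at time $k$, and Lemma \ref{rot} gives
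\begin{equation}\label{slope}
u_k(e)+u_{k+1}(e)=\ell_e-S_k(e).
\end{equation}
If $F_k$ is full, the smaller class vanishes at its far end. At time $k$ that class then carries no chains, and its edges have $u_k=0$.

\begin{lem}\label{full}
Suppose that all the $F_k$ are full. Then each level of $X_R$ is of one of two kinds.
\begin{enumerate}
\item[(i)] It has $B$ on one side and $C$ on the other, and all its edges have the same length $\ell$. At each time, every corner of the larger class on this level carries a chain of length $\ell q_A$.
\item[(ii)] It is bordered by a single class and has no active zero. Its edges stay proportional to the circumferences of that class.
\end{enumerate}
\end{lem}

\begin{proof}
A non-empty chain always lies on the larger class. So the corners at an active zero alternate between $B$ and $C$.

For an edge $e$ of type $B|C$, equation \eqref{slope} gives $S_k(e)=\ell_e$ for all $k$. Chains cross $e$ from $C$ to $B$ at one endpoint, and from $B$ to $C$ at the other. The first endpoint thus contributes for even $k$ only, and the second for odd $k$ only. Both are therefore active, and every second corner at each of them carries a chain of length $\ell_eq_A$. Propagating along the level gives (i).

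A level with no edge of type $B|C$ is bordered by one class and has no active zero. For its edges, $u_k=0$ when that class is the smaller one. By \eqref{slope}, $u_k=\ell_e$ when it is the larger one.
\end{proof}

\begin{lem}\label{allfull}
Theorem \ref{codim} holds if all walls of $\N$ are full.
\end{lem}

\begin{proof}
The two boundary rays of $F=I_C$ have only the class $C$ in common, and every edge survives on one of them. It therefore suffices to show that, on each of these rays, adjacent cylinders have commensurable circumferences. Consider $R=\{q_A=0\}$. For edges of type $B|C$ this follows from Lemma \ref{full}(i).

Fix a potential $\rho$ on $X_R$ that increases across $C$. By \eqref{balance2} and Lemma \ref{full}, the levels of kind (ii) are those with $\rho=0$. The edges on any other level have length $\mu|\rho|$, for a constant $\mu$. A level with $\rho>0$ has below it only the class across which $\rho$ increases.

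Flip $C$. The same description holds afterwards, with a constant $\mu'$, and $\rho$ now increases across $B$. An end of $B$ with $\rho=0$ sees nothing and does not move. An end with $\rho\ne0$ either does not move or becomes adjacent to $C'$, so it still has $\rho\neq0$. The total length of these ends is $\mu\sum\kappa_P|\rho(P)|$ before the flip, and $\mu'\sum\kappa_P|\rho(P)|$ after it. Hence $\mu'=\mu$.

Consider an edge of type $C|C$. Across its two cylinders, $\rho$ goes from $-s$ to $0$ and from $0$ to $s'$. Their circumferences are integer multiples of $\mu s$ and $\mu s'$ respectively. Choose the shear so that a zero $P$ on top of the upper cylinder is seen through this edge. It is seen by the top of a cylinder $j\in B$, on which $\rho=-s$.

After the flip, this end has $\rho=s''\geq s'$. If $s''>s'$, then $P$ would have a cylinder of $C'$ below it, although $\rho(P)>0$. So $s''=s'$. Thus $c_j$ is an integer multiple of both $\mu s$ and $\mu s'$, and $s/s'\in\Q$. Edges of type $B|B$ are treated in the same way.
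\end{proof}

\subsection{Proof of Theorem \ref{codim}}

It remains to treat a wall with a boundary ray of type (T). Consider all walls obtained from it by repeated use of Lemma \ref{rot}. By Theorem \ref{planar}, all their rays with three classes lie at the same point, say
\[
[q_A:q_B:q_C]=[x:1:1+x]\in I_C,\qquad x>0 .
\]
One of these walls, $F=F_0$, joins such a ray $R'$ to $R=\{q_A=0\}$. We rotate at $R$.

\emph{Step 1. Odd times.}

For odd $k$, the wall $F_k\subset I_B$ is full. The walls obtained by rotating at its far end $\{q_C=0\}$ lie in $I_A\cup I_B$, so they are full too. Apply Lemma \ref{full} at that ray. Seen from $R$, it gives the following at every odd time.
\begin{enumerate}
\item[(a)] Every edge of $X_R$ has $u_k(e)\in\{0,\ell_e\}$, and $u_k(e)=0$ if $e$ borders $C$.
\item[(b)] Every non-empty chain is a single edge of type $A|B$.
\item[(c)] Suppose that an end of $j\in B$ borders $A$ or $C$. Then it consists of edges of type $A|B$ of a common length $sq_A$, alternating with unions of edges of $X_R$ of total length $sq_C$. In particular $\lambda_j\in\mathbb Zs$.
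\end{enumerate}

\emph{Step 2. The number $x$ is rational.}

Let $\Lambda$ be a level of $X_R$ maximizing a potential that increases across $C$. It has only $C$ below and only $B$ above. By (b), its chains lie on $B$ at odd times, and hence on $C$ at even times.

Every zero $P\in\Lambda$ is active. Indeed, take a real $\xi\in T_\N$ with $q_A(\xi)\neq0$. Then $\rho^\xi$ is a non-zero potential, so $\xi(\gamma_P)\neq0$. At an inactive zero, $\gamma_P$ would bound a disc in $X_F$.

Suppose first that some $F_k$ with $k$ even is full. By \eqref{slope}, $S_k(e)=\ell_e>0$ for all edges $e$ of $\Lambda$. So every corner of $C$ on $\Lambda$ carries a chain at even times, and every corner of $B$ does at odd times. By (c) at time $1$, the chain crossing $e$ between times $0$ and $1$ has length $\ell_eq_A$. Hence $u_0(e)=0$. On $R'$, this chain and $e$ have lengths $\ell_ex$ and $\ell_e$, and they lie on the same cylinder. Theorem \ref{planar} gives $x\in\Q$.

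Suppose instead that the far end of $F_k$ has type (T) for every even $k$. A chain at a zero of $\Lambda$ visits all corners of $C$ at that zero. It always borders the same cylinder of $A$. By (T), the cylinders of $C$ at that zero have equal heights. As $\Lambda$ is connected, this holds for all cylinders below $\Lambda$. By Theorem \ref{cyl}(3), their $\lambda_j$ all lie in $\Q\lambda$ for one number $\lambda$.

On $R'$, all edges of these cylinders therefore have length in $\Q\lambda(1+x)$. A chain of length $sq_A$ at $\Lambda$ thus satisfies $sx\in\Q\lambda(1+x)$. An edge $e$ of $\Lambda$ has length $\ell_e(1+x)-S_0(e)x$ on $R'$, by \eqref{slope} and (a), so $\ell_e\in\Q\lambda$.

For $j\in B$ above $\Lambda$, the number $\lambda_j$ is a sum of such $\ell_e$. By (c) it is also a multiple of such an $s$. Hence $x/(1+x)\in\Q$, and again $x\in\Q$.

\emph{Step 3. Conclusion.}

We show that the two cylinders along any edge of $X_F$ have commensurable $\lambda_j$. If the edge survives on $R'$, this follows from Theorem \ref{planar} and Step 2.

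Otherwise it is an edge $e$ of $X_R$ with $u_0(e)<0$. By (a) and \eqref{slope}, $S_0(e)>0$. So a chain, of length $sq_A$ say, lies on one of the two cylinders at time $0$ and on the other at time $1$. The $\lambda_j$ of the first is commensurable with $s$, by Theorem \ref{planar} and Step 2. So is that of the second, by (c). \qed

\section{Proof of Theorem \ref{main}}\label{sec:final}

Let $\M$ be an orbit closure of rank $r\geq3$, with arbitrary rel. We argue by induction on its dimension.

\subsection{Choosing the cylinders to collapse}

\begin{lem}\label{choose}
There are $X\in\M$, a generic horizontal class $D$ on $X$, and a non-empty subset $B\subset D$ with the following properties.
\begin{enumerate}
\item By deforming $D$ inside $\M$, one can shear $B$ by any parameter $\theta$ and send its heights to zero, while the heights of $D\setminus B$ stay positive.
\item If $s_j$ is a cross curve of $j\in B$, the functions $s_j/h_j$ on $T$ agree modulo real multiples of the period $c$ of a core curve of $D$.
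\item For every $\theta$, the vertical segments in $\overline B$ have bounded length.
\item If $\M$ has rel, some rel class is non-zero on the $s_j$. If not, $X$ is horizontally periodic with $r$ classes, and $B=D$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose first that $\M$ has a non-zero real rel class $\rho$. On the surface of Theorem \ref{cyl}(4), $\rho$ lies in the twist space, so it is non-zero across some cylinder. Perturb the surface so that the class $D$ of this cylinder is generic and gains no cylinders on nearby surfaces. Rotate it so that $D$ is horizontal.

Let $W\subset\R^D$ be the space of $(y_j)$ with $\sum y_j\gamma_j^*\in T$. If $\xi\in T$ is real and $\xi(c)=0$, then Theorem \ref{cyl}(1), applied to $X+i\ep\xi$, shows that $(\xi(s_j))\in W$. Choose a facet of the cone $W\cap\R_{\geq0}^D$ whose span does not contain $(\rho(s_j))$. Let $B$ be the set of coordinates vanishing on it. These coordinates are proportional on $W$, which gives (1), (2), and (4). Viewed as a function on the zeros, $\rho$ is strictly monotone across $B$, which gives (3).

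If $\M$ has no rel, take the surface of Theorem \ref{cyl}(4) with a generic class $B=D$. Then $W$ is a line, and (1) and (2) follow as before. If (3) failed, $\overline B$ would contain a periodic or minimal component of the vertical flow. By \cite{SW}, it would then contain a non-horizontal cylinder.

Let $D'$ be the class of that cylinder. The cocycles $\tau_A$ of the other horizontal classes vanish on its core curve, hence on all core curves of $D'$. So $D'$ lies in $\overline B$. Then $\tau_{D'}$ is non-zero on $c$, but vanishes on the edges between $B$ and the other classes. This contradicts genericity.
\end{proof}

As before, call $\theta$ critical if $\overline B$ contains a vertical saddle connection. For critical $\theta$, collapsing $B$ gives a boundary surface $Y_\theta$, by (3). Its vanishing cycles are spanned by these vertical saddle connections. By (2), they are all proportional on $T$, so $Y_\theta$ lies in a boundary variety $\N_\theta$ of codimension one.

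Call a boundary saddle connection of $B$ \emph{outer} if its other side is not in $B$. Every component of $Y_\theta$ contains the image of an outer saddle connection, whose period is a non-zero multiple of $c$. The factors of a product could be rescaled independently, so $\N_\theta$ is prime.

\begin{lem}\label{pieces}
For every critical $\theta$, the variety $\N_\theta$ has arithmetic components.
\end{lem}

\begin{proof}
If $r\geq4$ or $\M$ has rel, the components have rank at least three by Theorem \ref{bdry}(2). Their dimension is smaller than that of $\M$, and we conclude by induction.

Otherwise $Y_\theta$ is horizontally periodic with two classes $A$ and $C$. It is approached by the collapses of $B$ at nearby shears, on which the vanishing saddle connections are horizontal. Since $\dim\N_\theta=5$, there is a non-zero real rel class $\rho$ on $Y_\theta$.

The class $\rho$ pairs trivially with $T_{\N_\theta}$, so it is symplectically dual in $T$ to a vanishing saddle connection. It therefore pairs non-trivially with $\tau_B$, and is not a combination of $\tau_A$ and $\tau_C$.

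For small $\ep$, the surface $Y_\theta+i\ep\rho$ is horizontally periodic, as in Lemma \ref{flip}. Its twist space contains $\tau_A$, $\tau_C$, and $\rho$. By \S\ref{sec:walls} it lies on a wall, and Theorem \ref{codim} applies.
\end{proof}

\subsection{Comparing the components}

The image of $\overline B$ in $Y_\theta$ is a union of horizontal saddle connections. By Lemma \ref{choose}(2), their periods on $\N_\theta$ are multiples of $c$. By Lemma \ref{pieces}, all cycles with this property in one component of $Y_\theta$ have commensurable lengths. In particular, the outer saddle connections bordering one component of $X\setminus\overline B$ are commensurable.

We claim that all outer saddle connections are commensurable. Suppose not, and choose a direction in which the flow on $X$ is minimal. Some segment in this direction runs inside $\overline B$ between two incommensurable outer saddle connections $e$ and $e'$. After shearing $B$, this segment is vertical.

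Consider the strip of vertical segments from $e$ to $e'$ in its homotopy class. Its width is a concave piecewise linear function of $\theta$, positive on a bounded interval. The maximum is attained at a point where the slope changes. There, two zeros at different heights lie on the same side of the strip, so this value of $\theta$ is critical. In $Y_\theta$, the images of $e$ and $e'$ overlap in a segment of positive length. They lie in the same component, so they are commensurable. This proves the claim.

It follows that, for any critical $\theta$, all saddle connections of $Y_\theta$ whose periods are multiples of $c$ have commensurable lengths, whichever component they lie in. The circumference of each cylinder of $D$ is a sum of such lengths. By Theorem \ref{cyl}(2), $\M$ is arithmetic. \qed

\end{document}
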